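\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\II}{\mathcal{I}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}^{d-1}}
\newcommand{\no}{\mathbf{n}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ev}{E_{\mathrm{vol}}}
\newcommand{\Ew}{E_{\mathrm{weak}}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[From Schr\"odinger equations to capillary drops]
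{The sharp interface limit of nonlinear Schr\"odinger equations with a liquid phase:
Convergence rates towards the free boundary Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonlinear Schr\"odinger equations whose potential energy has one well at
vacuum and one at a positive density. The main examples are the cubic--quintic equation
and the equation for quantum droplets in $\R^d$, $d\in\{2,3\}$. We prove that on the
length scale $\eps^{-1}$ and the time scale $\eps^{-3/2}$ their solutions converge to
solutions of the incompressible Euler equations with a free boundary and surface tension,
for as long as the limit is a smooth drop without cavities. Only the convergence of the
initial density, momentum and energy is required, and the limit flow may have vorticity.
For well-prepared data we bound the relative energy by a multiple of $\eps$, and we show
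that this order is optimal. The model has no dissipation. Its role is taken over by a
virial identity that is localized on the diffuse interface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
A Schr\"odinger equation which is focusing at low density and defocusing at high density
has solutions that look like drops of liquid. Their density is almost constant in a large
region and falls to zero across a thin layer. In physics such states are treated as
incompressible inviscid fluids with surface tension. This is done both for the cubic--quintic
equation of nonlinear optics \cite{NMT} and for self-bound droplets in Bose--Einstein
condensates \cite{Pet}. The mathematical content of this picture is the claim that the
free boundary Euler equations with surface tension govern the Schr\"odinger dynamics on
large scales. In hydrodynamic variables, the claim is a sharp interface limit for an
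Euler--Korteweg system.

The static part of the picture is well understood. The energy of real-valued states is of
Modica--Mortola type \cite{Mod}, and ground states of large mass are close to balls of
constant density \cite{KOPV,LRN}. The stability of planar diffuse interfaces in
Euler--Korteweg models is studied in \cite{BDDJ}. To the best of our knowledge, the
dynamic claim has remained open.

Three groups of results come close to it. First, Euler equations have been derived from
Schr\"odinger and Korteweg models by modulated energies in the spirit of \cite{Br}; see
\cite{LZ,Ser,GLT}. These limits contain no capillary interface. Second, sharp interface
limits with fluid mechanical coupling are known for dissipative models. For the
Navier--Stokes/Allen--Cahn system we mention Hensel and Liu \cite{HL} for constant mobility,
Abels, Fischer and Moser \cite{AFM} for vanishing mobility, and the recent works
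\cite{AFLM,LT}. A conditional result for the Navier--Stokes--Korteweg system is given in
\cite{ADKK}. In phase-field models the relaxation mechanism matters for the result itself,
since convergence can fail when the mobility is too small \cite{AL}. Third, defects in
conservative equations have been shown to follow purely geometric laws, namely timelike
minimal surfaces \cite{Jer} and the binormal flow \cite{dPJMW}. There the limit problem
has no bulk equation.

In this paper we prove the dynamic claim. The result holds on the whole time interval on
which the limit solution is smooth, and it needs no symmetry, smallness or irrotationality.
It follows from a stability estimate for finite energy weak solutions of the
Euler--Korteweg system with quantum capillarity, valid in any dimension $d\geq2$; see
Theorem~\ref{theo:main}. For the two Schr\"odinger equations named above and $d\in\{2,3\}$
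such solutions exist globally, so the convergence statement in Corollary~\ref{cor:nls}
makes no assumption on the Schr\"odinger solution at positive times. We do assume that the
drop has no cavities, and we do not go beyond singularities of the limit flow.

We start from the idea of \cite{HL}. One adds a relative kinetic energy to a
Modica--Mortola energy that is calibrated by an extension of the limiting normal, one
complements the sum by a weighted error in the phase indicators, and one applies Gronwall's
lemma. The interfacial part of this functional is due to Fischer, Laux and Simon
\cite{FLS}, following \cite{JS,FH}. The argument in \cite{HL} uses dissipation for two
purposes, and each needs a substitute here.

The first purpose is to control the stretching of the transition layer by the flow.
Stretching produces a term which is linear in the failure of equipartition of energy, and
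therefore only of the size of the square root of the relative energy. This term was
identified in \cite{AFM} as the main obstacle at small mobility, and there it is absorbed by
the Allen--Cahn dissipation. We show that in the conservative model it is a time derivative,
up to errors which are linear in the relative energy. To see this we test the momentum
equation with a nonlinear function of the density, mollified on the scale of the layer.
Such a test field follows the actual interface and does not require a parametrization of it.
Density-dependent multipliers are familiar from interaction Morawetz estimates \cite{CKSTT}
and from compressible flow \cite{Lions}. The multiplier used here appears to be new.

The second purpose is to control the trace of the velocity error on the interface, which
enters the evolution of the phase error. We propagate the phase error only in a negative
norm, and we recover its weighted $L^1$ norm by interpolation with the tilt excess.

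\subsection{The phase-field model and its sharp interface limit}
We consider potentials $W=\frac12g^2$, where $g\in C^\infty([0,\infty))$ satisfies
\begin{equation}\label{eq:g}
\begin{gathered}
g(0)=g(1)=0,\qquad g'(0)>0>g'(1),\qquad g>0\text{ on }(0,1),\\
g<0\text{ on }(1,\infty),\qquad f+f|g'(f)|\leq C|g(f)|\quad\text{for }f\geq2.
\end{gathered}
\end{equation}
The surface tension constant is $\sigma:=\int_0^1g(f)\,df$. The Schr\"odinger equation is
\begin{equation}\label{eq:nls}
i\sqrt\eps\,\partial_tu_\eps=-\frac\eps2\Delta u_\eps
+\frac1{2\eps}\frac{W'(|u_\eps|)}{|u_\eps|}u_\eps\qquad\text{in }\R^d\times(0,T).
\end{equation}
Its solutions have the form $u_\eps(x,t)=u(x/\eps,t/\eps^{3/2})$, where $u$ solves
\eqref{eq:nls} with $\eps=1$. Thus $\eps\to0$ is a large scale limit of one fixed equation.
The cubic--quintic equation and the droplet equation of \cite{Pet} correspond, after
normalization, to
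\begin{subequations}
\begin{align}
\label{eq:ex1}g(f)&=f(1-f^2),&W'(f)/f&=1-4f^2+3f^4,\\
\label{eq:ex2}g(f)&=f(1-f)\sqrt{1+2f},&W'(f)/f&=1-6f^2+5f^3.
\end{align}
\end{subequations}
The amplitude plays the role of the phase field. We set
\begin{equation}\label{eq:madelung}
\vp_\eps:=|u_\eps|,\qquad\rho_\eps:=\vp_\eps^2,\qquad
j_\eps:=\sqrt\eps\Im(\bar u_\eps\nabla u_\eps)=\vp_\eps\Lambda_\eps,
\end{equation}
with $\Lambda_\eps:=0$ where $u_\eps=0$. With $P(f):=\frac12fW'(f)-W(f)$, these quantities
solve the Euler--Korteweg system
\begin{subequations}\label{eq:EK}
\begin{align}
\partial_t\rho_\eps+\Div j_\eps&=0,\\
\partial_tj_\eps+\Div\big(\Lambda_\eps\otimes\Lambda_\eps
+\eps\nabla\vp_\eps\otimes\nabla\vp_\eps\big)
+\nabla\Big(\frac1\eps P(\vp_\eps)-\frac\eps4\Delta\rho_\eps\Big)&=0,
\end{align}
\end{subequations}
whose energy is
\[
E_\eps[\vp,\Lambda]:=\int_{\R^d}\frac12|\Lambda|^2+\frac\eps2|\nabla\vp|^2+\frac1\eps W(\vp)\,dx.
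\]

The limit problem describes a drop $\Omega(t)$ with indicator function $\chi(\cdot,t)$
and boundary $\II(t)$. Let $\no_\II$ be the inner unit normal, let $V_\II$ be the normal speed,
and let $H_\II=-\Div_\II\no_\II$ be the mean curvature, which is positive for a ball.
The equations are
\begin{subequations}\label{eq:euler}
\begin{align}
\partial_tv+(v\cdot\nabla)v+\nabla p=0,\qquad\Div v&=0&&\text{in }\Omega(t),\\
V_\II=v\cdot\no_\II,\qquad p&=\sigma H_\II&&\text{on }\II(t).
\end{align}
\end{subequations}

\section{Main result}

Let $\psi_\eps:=\int_0^{\min\{\vp_\eps,1\}}g(f)\,df$. We compare the two models by means of
the relative energy
\begin{equation}\label{eq:E}
E(t):=\int_{\R^d}\frac12|\Lambda_\eps-\vp_\eps v|^2
+\frac\eps2|\nabla\vp_\eps|^2+\frac1\eps W(\vp_\eps)-\xi\cdot\nabla\psi_\eps\,dx
\end{equation}
and the error in the phase indicators
\begin{equation}\label{eq:Evol}
\Ev(t):=\int_{\R^d}|\rho_\eps-\chi|\,\vartheta\,dx,\qquad
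\vartheta:=\min\{\dist(\cdot,\II(t)),1\}.
\end{equation}
Here $v$ is extended to a solenoidal field on $\R^d$, and $\xi$ is an extension of $\no_\II$.
Both extensions depend only on the limit solution and are fixed in
Subsection~\ref{subsec:def}.

\begin{theorem}[Error estimates for general initial data]\label{theo:main}
Let $d\geq2$ and $M\geq1$, let $W$ satisfy \eqref{eq:g}, and let $(\chi,v)$ be a strong solution
of \eqref{eq:euler} on $[0,T]$ in the sense of Definition~\ref{def:strong}.
There is a constant $C=C(W,\chi,v,T,M)$ with the following property.
If $\eps\in(0,\frac12)$ and $(\vp_\eps,\Lambda_\eps)$ is a weak solution of \eqref{eq:EK} in
the sense of Definition~\ref{def:weak} whose initial mass $\int\rho_\eps(\cdot,0)\,dx$ and
initial energy are at most $M$, then at all admissible times $t\in[0,T]$
\begin{align}
\label{eq:main1}E(t)+\Ev(t)&\leq C\big(E(0)+\Ev(0)+\eps\big),\\
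\label{eq:main2}
\|(\rho_\eps-\chi)(t)\|_{L^1}^2+\|(j_\eps-\chi v)(t)\|_{L^1}^2&\leq C\big(E(0)+\Ev(0)+\eps\big).
\end{align}
\end{theorem}

\begin{corollary}[Sharp interface limit and convergence rates]\label{cor:nls}
Let $d\in\{2,3\}$, let $W$ be given by \eqref{eq:ex1} or \eqref{eq:ex2}, and let $(\chi,v)$ be
a strong solution of \eqref{eq:euler} on $[0,T]$ with initial data $(\chi_0,v_0)$. Let $u_\eps$ be the
global solution of \eqref{eq:nls} with initial data $u_{\eps,0}\in H^1(\R^d;\mathbb C)$, and set
\[
\mathrm{Err}_\eps:=\sup_{t\in[0,T]}\big(\|(\rho_\eps-\chi)(t)\|_{L^1}+\|(j_\eps-\chi v)(t)\|_{L^1}\big).
\]
\begin{itemize}[leftmargin=0.8cm]
\item[i)] Suppose that, as $\eps\to0$, we have $\rho_\eps(0)\to\chi_0$ in $L^1$,
$j_\eps(0)\to\chi_0v_0$ in distributions, and
\[
\int_{\R^d}\frac\eps2|\nabla u_{\eps,0}|^2+\frac1\eps W(|u_{\eps,0}|)\,dx
\to\int_{\Omega(0)}\frac12|v_0|^2\,dx+\sigma\HH(\II(0)).
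\]
Then $\mathrm{Err}_\eps\to0$.
\item[ii)] There are initial data for which $\mathrm{Err}_\eps\leq C\eps^{1/4}|\log\eps|^{1/2}$.
\item[iii)] If $v_0$ is a gradient in $\Omega(0)$, there are initial data for which
$E+\Ev\leq C\eps$ on $[0,T]$ and $\mathrm{Err}_\eps\leq C\eps^{1/2}$.
\end{itemize}
\end{corollary}

The order $\eps$ for the error functionals cannot be improved by any choice of data.
We make no such claim for the $L^1$ rates.

\begin{proposition}[Optimality]\label{prop:opt}
In the setting of Theorem~\ref{theo:main}, suppose that $\nabla p$ does not vanish identically
in the liquid. Then every family of weak solutions with initial mass and energy at most $M$
satisfies
\[
\liminf_{\eps\to0}\ \eps^{-1}\|E+\Ev\|_{L^\infty(0,T)}>0.
\]
\end{proposition}

The proofs are given in Section~\ref{sec:proofs}. Section~\ref{sec:functional} contains the
coercivity properties of the two functionals and the interpolation inequality.
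In Section~\ref{sec:evol} we estimate the growth of the relative energy up to the stretching
term, and in Section~\ref{sec:virial} we remove that term. Section~\ref{sec:weak} treats the
phase error. We first state the two solution concepts. The first one is modeled on \cite{AM}.

\begin{definition}[Weak solutions of the Euler--Korteweg system]\label{def:weak}
Let $0\leq\vp\in L^\infty(0,T;H^1(\R^d))$ and $\Lambda\in L^\infty(0,T;L^2(\R^d;\R^d))$, with values at
$t=0$ of finite mass and energy. Put $\rho=\vp^2$, $j=\vp\Lambda$, and
\[
\mathcal P[X]:=\int_{\R^d}\eps\nabla\vp\otimes\nabla\vp:\nabla X+\frac1\eps P(\vp)\Div X
+\frac\eps4\nabla\rho\cdot\nabla\Div X\,dx.
\]
We call $(\vp,\Lambda)$ a \emph{weak solution} of \eqref{eq:EK} if there is a set of
\emph{admissible times}, which contains $0$ and has full measure in $[0,T]$, such that
\begin{subequations}
\begin{align}
\label{eq:energy}E_\eps[\vp(t),\Lambda(t)]&\leq E_\eps[\vp(0),\Lambda(0)],\\
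\label{eq:mass}\Big[\int\rho\phi\,dx\Big]_0^t&=\int_0^t\!\!\int\rho\,\partial_t\phi+j\cdot\nabla\phi\,dx\,dt',\\
\label{eq:mom}\Big[\int j\cdot X\,dx\Big]_0^t&=\int_0^t\Big(\int j\cdot\partial_tX
+\Lambda\otimes\Lambda:\nabla X\,dx+\mathcal P[X]\Big)dt'
\end{align}
\end{subequations}
for all admissible $t$ and all smooth $\phi$ and $X$ with compact support in $\R^d\times[0,T]$.
\end{definition}

All terms make sense because $|P(f)|\leq C(f^2+W(f))$. By truncation and mollification,
\eqref{eq:mass} extends to bounded Lipschitz functions $\phi$. In particular, mass is conserved.
Likewise, \eqref{eq:mom} extends to compactly supported $X$ for which $X$, $\nabla X$ and
$\nabla^2X$ are Lipschitz in $(x,t)$. We check in Appendix~\ref{app} that the solutions in
Corollary~\ref{cor:nls} give weak solutions for which every time is admissible.

\begin{definition}[Strong solutions of the sharp interface limit]\label{def:strong}
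Let $\Omega(0)\subset\R^d$ be a nonempty bounded open set with smooth boundary such that
$\R^d\setminus\overline{\Omega(0)}$ is connected. Let $\Omega(t)=\Psi(\Omega(0),t)$, where
$\Psi(\cdot,t)$, $t\in[0,T]$, is a smooth family of diffeomorphisms of $\R^d$ which equal the
identity for $t=0$ and outside a fixed ball. We call $(\chi,v)$ a \emph{strong solution} if $v$
and some function $p$ are smooth on $\bigcup_{t\in[0,T]}\overline{\Omega(t)}\times\{t\}$ and satisfy
\eqref{eq:euler} pointwise.
\end{definition}

The drop may have several components. Only finitely many derivatives enter the proofs.
For the local well-posedness of \eqref{eq:euler} we refer to \cite{CS,SZ}.

\section{The relative energy functional}\label{sec:functional}

Until the end of Section~\ref{sec:weak} we work in the setting of Theorem~\ref{theo:main}, at
admissible times. Constants $c,C>0$, including those implicit in $O(\cdot)$, depend only on
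$(W,\chi,v,T,M)$. We drop the index $\eps$ from the unknowns, we write $g$ and $g'$ for
$g(\vp)$ and $g'(\vp)$, and integrals without a domain are over $\R^d$.

\subsection{Definition of the relative energy functional}\label{subsec:def}
We extend $v$ and $p$ to smooth functions with compact support in $\R^d\times[0,T]$ such that
$\Div v=0$ everywhere; see Appendix~\ref{app}. This is the only step that uses the absence of
cavities. We write $D_t:=\partial_t+v\cdot\nabla$ and $S:=\frac12(\nabla v+\nabla v^{\mathsf T})$,
where $(\nabla v)_{ik}=\partial_kv_i$.

Let $s_\II(\cdot,t)$ be the signed distance to $\II(t)$, positive in $\Omega(t)$. Fix
$\delta\in(0,1)$ such that $s_\II$ is smooth on $\{|s_\II|<3\delta\}$, and put
$\TT=\TT(t):=\{|s_\II(\cdot,t)|\leq\delta\}$. Let $\no$ be a smooth, compactly supported field
with $|\no|\leq1$ and $\no=\nabla s_\II$ on $\{|s_\II|\leq2\delta\}$. Let
$\bar\eta\colon\R\to[0,1]$ be smooth and supported in $[-1,1]$, with
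$cs^2\leq1-\bar\eta(s)\leq Cs^2$ for $|s|\leq1$. As in \cite{FLS,HL} we define
\[
\eta:=\bar\eta(s_\II/\delta),\qquad\xi:=\eta\,\no .
\]
Then $1-\eta\geq c\vartheta^2$, and on $\II$ we have $\xi=\no_\II$ and $\sigma\Div\xi=-p$.
Finally, let
\[
w:=\Lambda-\vp v,\qquad e:=\frac\eps2|\nabla\vp|^2+\frac{g^2}{2\eps},\qquad
\ex:=e-\xi\cdot\nabla\psi,\qquad b:=\sqrt\eps\,\nabla\vp-\frac g{\sqrt\eps}\,\no .
\]
Thus $j=\rho v+\vp w$ and $E=\int\frac12|w|^2+\ex\,dx$. Since
$\nabla\psi=\one_{\{\vp<1\}}g\nabla\vp$, we have $|\nabla\psi|\leq e$. Hence $\ex\geq0$ and
\begin{equation}\label{eq:apriori}
\int\rho+e\,dx+E+\Ev\leq C.
\end{equation}

\subsection{Coercivity properties of the relative energy functional}
Let $g_-:=\max\{-g,0\}$, which vanishes on $[0,1]$. For $f\geq0$, $\bar f\in[0,1]$ and
$\tau\in[\frac14,\frac34]$, assumption \eqref{eq:g} gives
\begin{subequations}
\begin{gather}
\label{eq:g1}|g(f)|+f|g'(f)|\leq C\big(f+g_-(f)\big),\qquad(f-1)_+\leq Cg_-(f),\\
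\label{eq:g2}|g(f)-g(\bar f)|+|fg'(f)-\bar fg'(\bar f)|\leq C\big(|f-\bar f|+g_-(f)\big),\\
\label{eq:g3}\Big|\int_0^{\min\{f,1\}}g-\sigma f^2\Big|+\big|f^2-\one_{\{f>\tau\}}\big|\leq Cf|g(f)|.
\end{gather}
\end{subequations}
For a set $A$ of finite perimeter with inner normal $\no_A$ we put
\[
E_A:=\int(1-\xi\cdot\no_A)\,d|\nabla\chi_A|.
\]

\begin{lemma}\label{lem:coerc}
Almost everywhere in $\R^d$ we have
\begin{equation}\label{eq:c1}
|b|^2+\frac{g_-^2}\eps+\big(1-\eta+\one_{\{\vp\geq1\}}\big)e\leq C\ex.
\end{equation}
Moreover,
\begin{equation}\label{eq:c2}
\int\vp|g|+\eps|\nabla\rho|+|\psi-\sigma\rho|\,dx\leq C\big(\eps+\sqrt{\eps E}\big),
\end{equation}
and there is a set $A$ of finite perimeter such that
\begin{equation}\label{eq:c3}
E_A\leq CE,\qquad\|\rho-\chi_A\|_{L^1}\leq C\big(\eps+\sqrt{\eps E}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\ex=e$ on $\{\vp\geq1\}$ and $\ex=\frac\eta2|b|^2+(1-\eta)e$ on $\{\vp<1\}$.
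Together with $|b|^2\leq4e$, this proves \eqref{eq:c1}.

By \eqref{eq:c1}, \eqref{eq:apriori} and the Cauchy--Schwarz inequality,
$\int(1-\eta+\one_{\{\vp\geq1\}})\vp|g|\,dx\leq C\sqrt{\eps E}$. On $\TT$ we have
$g=\eps\,\no\cdot\nabla\vp-\sqrt\eps\,\no\cdot b$, so that
\[
\int_{\{\vp<1\}}\eta\vp g\,dx=-\frac\eps2\int\min\{\rho,1\}\Div\xi\,dx
-\sqrt\eps\int_{\{\vp<1\}}\vp\,\xi\cdot b\,dx\leq C\big(\eps+\sqrt{\eps E}\big).
\]
This bounds $\int\vp|g|\,dx$. The other terms in \eqref{eq:c2} are then controlled by
$\eps|\nabla\rho|\leq2\vp|g|+2\sqrt\eps\vp|b|$ and by \eqref{eq:g3}.

The coarea formula gives
$\int_0^1g(\tau)E_{\{\vp>\tau\}}\,d\tau=\int|\nabla\psi|-\xi\cdot\nabla\psi\,dx\leq E$. Hence
$A=\{\vp>\tau\}$ satisfies $E_A\leq CE$ for some $\tau\in[\frac14,\frac34]$. The second bound in
\eqref{eq:c3} follows from \eqref{eq:g3} and \eqref{eq:c2}.
\end{proof}

\subsection{Error in the phase indicators}
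For integrable functions on $\R^d$ or on $\II(t)$ we use the negative norm
$\|h\|_*:=\sup\{\int h\phi:\|\phi\|_{W^{1,\infty}}\leq1\}$, and we set
\[
\Ew:=\|\rho-\chi\|_*^2.
\]

\begin{lemma}\label{lem:interp}
We have
\begin{equation}\label{eq:L1}
\Ew\leq\|\rho-\chi\|_{L^1}^2\leq C(E+\Ev+\eps).
\end{equation}
For every $\lambda\in(0,1)$ there is a constant $C_\lambda$, independent of $\eps$ and $t$, such that
\begin{equation}\label{eq:interp}
\Ev\leq\lambda E+C_\lambda(\Ew+\eps).
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the set from Lemma~\ref{lem:coerc}, and abbreviate
\[
V:=\|\chi_A-\chi\|_{L^1},\qquad V_\vartheta:=\int|\chi_A-\chi|\vartheta\,dx,\qquad V_*:=\|\chi_A-\chi\|_*.
\]
These three numbers are bounded by $C$. So is the perimeter of $A$, which equals
$E_A-\int_A\Div\xi\,dx$. The proof has three steps.

\textit{Step 1: Reduction to sets.}
For $\tau\in(0,1)$ we have $V\leq C\tau+V_\vartheta/\tau$, and therefore $V^2\leq CV_\vartheta$.
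With \eqref{eq:c3} this gives \eqref{eq:L1}. Mollification on the scale $\tau$ shows that
$V\leq C\tau+CV_*/\tau$, and therefore
\begin{equation}\label{eq:V}
V^2\leq CV_*.
\end{equation}
By \eqref{eq:c3}, \eqref{eq:apriori} and Young's inequality, \eqref{eq:interp} follows once we
prove, for every $\lambda\in(0,1)$,
\begin{equation}\label{eq:interpSet}
V_\vartheta\leq\lambda E_A+C_\lambda V_*^2.
\end{equation}

\textit{Step 2: Slicing.}
Let $U(y,s):=\chi_A(y+s\no_\II(y))$ for $y\in\II=\II(t)$ and $|s|<\delta$. In $\TT$ we have
$1-\xi\cdot\no_A=1-\eta+\frac\eta2|\no_A-\no|^2\geq c(s_\II^2+|\no_A-\no|^2)$. Up to bounded
factors, the measures $|\nabla_yU|$ and $(\partial_sU)_-$ are dominated by the pullbacks of
$|\no_A-\no||\nabla\chi_A|$ and $(\no_A\cdot\no)_-|\nabla\chi_A|$. Integrating over
$\II\times(-\delta,\delta)$ and using the perimeter bound, we obtain
\begin{equation}\label{eq:slice}
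\int d|\nabla_yU|\leq C\sqrt{E_A},\qquad\int|s|\,d|\nabla_yU|+\int d(\partial_sU)_-\leq CE_A.
\end{equation}
Define
\[
h(y):=\int_{-\delta}^\delta\Big(1-\frac{|s|}\delta\Big)(U-\one_{\{s>0\}})\,ds,\qquad
m(y):=-\int_{-\delta}^\delta s\,(U-\one_{\{s>0\}})\,ds.
\]
Note that $m=\int_{-\delta}^\delta|s||U-\one_{\{s>0\}}|\,ds$. By \eqref{eq:slice} and the area formula,
\begin{equation}\label{eq:hm}
|\nabla h|(\II)\leq C\sqrt{E_A},\quad|\nabla m|(\II)\leq CE_A,\quad
\|h\|_*\leq CV_*,\quad\|m\|_{L^1(\II)}\leq CV.
\end{equation}
By one-dimensional slicing \cite[Section~3.11]{AFP} and \eqref{eq:slice}, the set of $y$ for which
$U(y,\cdot)$ is not nondecreasing has measure at most $CE_A$. For almost every other $y$ we have
$U(y,\cdot)=\one_{\{s>s_0\}}$ with some $|s_0|\leq\delta$. For such $y$ it holds that $m=s_0^2/2$ and
$|h|\geq|s_0|/2$. We apply the Cauchy--Schwarz inequality on the exceptional set and find
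\begin{equation}\label{eq:sqrtm}
\|\sqrt m\|_{L^1(\II)}^2\leq C\|h\|_{L^1(\II)}^2+CE_AV.
\end{equation}

\textit{Step 3: Interpolation.}
For every $\lambda'>0$ and all $k\in BV(\II)$,
\begin{equation}\label{eq:ehrling}
\|k\|_{L^1(\II)}\leq\lambda'|\nabla k|(\II)
+C_{\lambda'}\min\big\{\||k|^{1/2}\|_{L^1(\II)}^2,\|k\|_*\big\}.
\end{equation}
Otherwise there would be a sequence of unit $L^1$ norm, bounded in $BV$, along which the minimum
tends to zero. By compactness a subsequence would converge in $L^1$, and its limit would both vanish
and have unit norm. The constant is uniform in $t$, as one sees by pulling back to $\II(0)$
with $\Psi$.

We apply \eqref{eq:ehrling} to $m$ with parameter $\lambda_1$ and to $h$ with parameter $\lambda_2$.
By \eqref{eq:hm} and \eqref{eq:sqrtm},
\begin{equation}\label{eq:m}
\|m\|_{L^1(\II)}\leq C\lambda_1E_A+C_{\lambda_1}\big(\lambda_2^2E_A+C_{\lambda_2}V_*^2+VE_A\big).
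\end{equation}
Next, let $V':=\int_{\R^d\setminus\TT}|\chi_A-\chi|\,dx\leq V$. Multiply $\chi_A-\chi$ by a cutoff
which vanishes on $\{|s_\II|\leq\delta/2\}$ and equals one outside $\TT$. The Sobolev inequality
in $BV(\R^d)$ gives $(V')^{1-1/d}\leq C(E_A+\|m\|_{L^1(\II)})$. Consequently,
\begin{equation}\label{eq:far}
V_\vartheta\leq C\|m\|_{L^1(\II)}+V'\leq C\|m\|_{L^1(\II)}+CV^{1/d}E_A.
\end{equation}
We choose first $\lambda_1$ and then $\lambda_2$ small. Then \eqref{eq:V}, \eqref{eq:m} and
\eqref{eq:far} prove \eqref{eq:interpSet} whenever $V_*$ is below a threshold depending on $\lambda$.
Above the threshold, \eqref{eq:interpSet} holds because $V_\vartheta\leq C$.
\end{proof}

\section{Estimate on the time evolution of the relative energy}\label{sec:evol}

Weak solutions give no control on $\partial_t\psi$. We therefore differentiate the functional
\[
F:=\int\frac12|w|^2+e\,dx-\sigma\HH(\II(t))-\int(\rho-\chi)p\,dx,
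\]
which differs from the energy by terms that are affine in $(\rho,j)$. The normal strain rate and
the stretching term are
\begin{equation}\label{eq:stretch}
a:=\eta\,\no\cdot S\no,\qquad\mathcal S:=\frac1{\sqrt\eps}\int a\,g\,\no\cdot b\,dx.
\end{equation}
Lemma~\ref{lem:coerc} only gives $|\mathcal S|\leq C\sqrt E$.

\begin{proposition}\label{prop:F}
At all admissible times $t$,
\begin{align}
\label{eq:EF}|E-F|&\leq C\big(\Ev+\eps+\sqrt{\eps E}\big),\\
\label{eq:Fevol}F(t)&\leq F(0)-\int_0^t\mathcal S\,dt'+C\int_0^t(E+\Ev+\eps)\,dt'.
\end{align}
\end{proposition}

\begin{proof}
Since $\HH(\II(t))=-\int\chi\Div\xi\,dx$, we have
\[
E-F=\int(\psi-\sigma\rho)\Div\xi\,dx+\int(\rho-\chi)(p+\sigma\Div\xi)\,dx.
\]
The function $p+\sigma\Div\xi$ vanishes on $\II$ and is thus $O(\vartheta)$. Now \eqref{eq:c2} yields
\eqref{eq:EF}. We prove \eqref{eq:Fevol} in three steps.

\textit{Step 1: Use of the conservation laws.}
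We have
\[
\int\frac12|w|^2+e\,dx=E_\eps[\vp,\Lambda]-\int j\cdot v\,dx+\frac12\int\rho|v|^2\,dx.
\]
We use \eqref{eq:energy}, \eqref{eq:mass} with $\phi=\frac12|v|^2-p$, and \eqref{eq:mom} with $X=v$.
For the limit solution, $\frac d{dt}\int\chi p\,dx=\int\chi D_tp\,dx$ and
$\frac d{dt}\HH(\II)=\int_\II\Div_\II v\,d\HH=-\int_\II a\,d\HH$. Because $\Div v=0$, we obtain
\begin{equation}\label{eq:F1}
\begin{aligned}
F(t)-F(0)&\leq-\int_0^t\!\!\int\vp w\cdot(D_tv+\nabla p)+w\cdot Sw\,dx\,dt'+\int_0^t\mathrm{Res}\,dt',\\
\mathrm{Res}&:=-\int\eps\nabla\vp\cdot S\nabla\vp\,dx+\sigma\int_\II a\,d\HH-\int(\rho-\chi)D_tp\,dx.
\end{aligned}
\end{equation}
The Euler equation gives $|D_tv+\nabla p|\leq C(1-\chi)\vartheta$, and
$\int\rho(1-\chi)\vartheta^2\,dx\leq\Ev$. Hence the first spatial integral in \eqref{eq:F1} is
$O(E+\Ev)$.

\textit{Step 2: The capillary stress.}
Let $N:=2S\xi-a\no$. We claim that
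\begin{equation}\label{eq:F2}
\eps\nabla\vp\cdot S\nabla\vp=N\cdot\nabla\psi+\frac1{\sqrt\eps}a\,g\,\no\cdot b+O(\ex).
\end{equation}
On $\{\vp\geq1\}$ and outside $\TT$, every term is $O(e)=O(\ex)$. On $\{\vp<1\}\cap\TT$ the
definition of $b$ gives
\[
\eps\nabla\vp\cdot S\nabla\vp=b\cdot Sb+2\nabla\psi\cdot S\no-\frac{g^2}\eps\,\no\cdot S\no,\qquad
\frac{g^2}\eps=\no\cdot\nabla\psi-\frac g{\sqrt\eps}\,\no\cdot b.
\]
We insert the second identity into the first and multiply by $\eta$. Then \eqref{eq:F2} follows from
\eqref{eq:c1}. Since $N\cdot\no_\II=a$ on $\II$, integration by parts and \eqref{eq:c2} lead to
\begin{equation}\label{eq:F3}
\begin{aligned}
\mathrm{Res}&=-\mathcal S+\int(\psi-\sigma\chi)\Div N\,dx-\int(\rho-\chi)D_tp\,dx+O(E)\\
&=-\mathcal S+\int(\rho-\chi)(\sigma\Div N-D_tp)\,dx+O(E+\eps).
\end{aligned}
\end{equation}

\textit{Step 3: Evolution of the curvature.}
It remains to show that $D_tp=\sigma\Div N$ on $\II$, for then the last integral in \eqref{eq:F3}
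is $O(\Ev)$. Near $\II$ consider the field
\[
\Gamma:=(\mathrm{Id}-\no\otimes\no)\nabla(D_ts_\II)=D_t\no+(\nabla v)^{\mathsf T}\no-(\no\cdot S\no)\no.
\]
The kinematic condition says that $D_ts_\II=0$ on $\II$, so $\Gamma=0$ on $\II$. Since
$\no\cdot\Gamma$ vanishes identically, we get
$\Div\Gamma=(\no\cdot\nabla)(\no\cdot\Gamma)=0$ on $\II$. Using $\Div v=0$, and that $\eta=1$ and
$\nabla\eta=0$ on $\II$, we conclude that on $\II$
\[
D_t\Div\no=\Div\big(D_t\no-(\no\cdot\nabla)v\big)=\Div\Gamma-\Div N=-\Div N.
\]
The derivative $D_t$ is tangent to the space-time interface, on which $p=-\sigma\Div\no$.
This proves the required identity.
\end{proof}

\section{A virial identity for the stretching term}\label{sec:virial}

We now write $\mathcal S$ as the time derivative of a quantity of size $\eps$, up to admissible
errors. The following picture motivates the construction but is not used in the proofs. If a flat layer
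is subject to the normal strain rate $a$, then it can keep its optimal profile only if the normal velocity
inside the layer is corrected by $-\eps a\zeta(s/\eps)$. Here $s$ is the distance to the center of the
layer and $\zeta$ is the function in Lemma~\ref{lem:Z}. The position of the layer is not known to
precision $\eps$. We therefore read off $s/\eps$ from a local average of the density.

\subsection{Construction of the multiplier}
Let $q$ be the optimal profile, defined by $q'=g(q)$ and $q(0)=\frac12$. For a unit vector $n$ and
$h\in\R$ we write $q_{n,h}(y):=q(y\cdot n-h)$. Put
\[
c_*:=\tfrac14\min\{g'(0),-g'(1)\},\qquad\alpha:=c_*/3,\qquad\gamma:=\alpha/\sqrt d.
\]
Since $(\log g(q))'=g'(q)$, we have $g(q(s))\leq Ce^{-3c_*|s|}$. Let $G$ be the probability density
on $\R^d$ which is proportional to $\exp(-\alpha\sqrt{1+|y|^2})$. It satisfies
\begin{equation}\label{eq:G}
|\nabla G|\leq\alpha G,\qquad|\nabla^kG|\leq C_kG.
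\end{equation}
The next lemma relies on the fact that $G$ decays more slowly than $q'$.

\begin{lemma}\label{lem:Z}
There are a smooth solution $\zeta\colon\R\to\R$ of
\begin{equation}\label{eq:zeta}
\tfrac12q\zeta''+\tfrac12\big(3g(q)-qg'(q)\big)\zeta'=g(q)
\end{equation}
and a function $Z\in C^3(\R)$ such that $Z=0$ on $[0,\infty)$, the derivatives $Z',Z'',Z'''$ are
bounded, and
\begin{equation}\label{eq:Z}
Z\big(\log(G*q_{n,h}^2)(y)\big)=\zeta(y\cdot n-h)\qquad\text{for all }n,h,y.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: The function $\zeta$.}
The function $k(f):=g(f)/f$ is smooth on $[0,1]$ and positive on $[0,1)$. Let
$Q(s):=q(s)^{-2}\int_{-\infty}^sq^2$. For $s\leq0$ we have $(q^2)'=2k(q)q^2\geq cq^2$. Hence
$0<Q\leq C(1+s_+)$ on $\R$, and $Q'=1-2k(q)Q$. Define
\[
\zeta(s):=-\int_s^\infty2k(q)Q\,ds'.
\]
Then $\frac12\zeta''=qk(q)k'(q)Q+k(q)-2k(q)^2Q$, which means that
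\[
\tfrac12\zeta''+\big(k(q)-\tfrac12qk'(q)\big)\zeta'=k(q).
\]
Multiplication by $q$ gives \eqref{eq:zeta}. The function $k\circ q$ and its first two derivatives are
$O(e^{-3c_*s_+})$. It follows that $Q'$ and $Q''$ are bounded and that
\begin{equation}\label{eq:zetabound}
|\zeta'|+|\zeta''|+|\zeta'''|\leq Ce^{-2c_*s_+}.
\end{equation}

\textit{Step 2: The function $Z$.}
Let $G_1$ be the one-dimensional marginal of the radial function $G$, and let $R:=G_1*q^2$. Then
$(G*q_{n,h}^2)(y)=R(y\cdot n-h)$. The function $R$ increases from $0$ to $1$. By \eqref{eq:G},
the first three derivatives of $\ell:=\log R$ are bounded.

We have $|G_1'|\leq\alpha G_1$, and $(q^2)'$ is a probability density with
$\int(q^2)'e^{\alpha|s|}\,ds<\infty$. Therefore $cG_1\leq R'\leq CG_1$. For $s\geq0$ this gives
$\ell'\geq R'\geq ce^{-\alpha s}$. The function $G_1$ is log-concave, being a marginal of a log-concave
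function. For $s\leq0\leq\tau$ we thus have $G_1(s-\tau)/G_1(s)\leq G_1(-\tau)/G_1(0)$.
Integration in $\tau$ shows that $R(s)\leq CR'(s)$ for $s\leq0$. Altogether,
\[
\ell'\geq ce^{-\alpha s_+}\qquad\text{on }\R.
\]
We define $Z:=\zeta\circ\ell^{-1}$ on $(-\infty,0)$, so that \eqref{eq:Z} holds. The chain rule and
\eqref{eq:zetabound} give $|Z^{(i)}(\ell(s))|\leq Ce^{(5\alpha-2c_*)s_+}$ for $i=1,2,3$. Since
$5\alpha<2c_*$ and $\zeta(+\infty)=0$, the extension of $Z$ by zero has the stated properties.
\end{proof}

\subsection{Rigidity of the optimal profile}
In this subsection lengths are measured in units of $\eps$. For $0\leq f\in H^1(\R^d)$ and a unit
vector $n$ we define the local excess
\[
J_n[f]:=\int\big(|\nabla f-g(f)n|^2+g_-(f)^2\big)e^{-\gamma|y|}\,dy.
\]
It is not assumed to be small.

\begin{lemma}\label{lem:rigid}
We have $\displaystyle\inf_{h\in\R}\int|f-q_{n,h}|^2G\,dy\leq CJ_n[f]$.
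\end{lemma}

\begin{proof}
\textit{Step 1: One dimension.}
Let $u\in H^1_{\mathrm{loc}}(\R;[0,1])$ and $\beta:=u'-g(u)$. We claim that
\begin{equation}\label{eq:1d}
\inf_h\int_\R|u-q(\cdot-h)|^2e^{-\gamma|s|}\,ds\leq CI,\qquad I:=\int_\R\beta^2e^{-\gamma|s|}\,ds.
\end{equation}
The constants $0$ and $1$ are limits of translates of $q$ in this weighted norm. We may therefore take
the infimum over all solutions $\bar q$ of $\bar q'=g(\bar q)$ with values in $[0,1]$.

Let $\kappa_0>0$ be a small constant, and let $L>0$ be such that
$\|\beta\|_{L^2(-L,L)}\leq\kappa_0$. Choose $s_0\in[-L,L]$ with $u(s_0)=\frac12$ if there is such
a point. Otherwise let $s_0:=-L$ if $u>\frac12$ on $[-L,L]$, and $s_0:=L$ if $u<\frac12$ there.
Let $\bar q$ be the solution with $\bar q(s_0)=u(s_0)$. The difference $D:=u-\bar q$ satisfies
\[
D'=\big(g'(\bar q)+\epsilon_D\big)D+\beta,\qquad|\epsilon_D|\leq C_1|D|,\qquad D(s_0)=0.
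\]
If $s_0<L$, then $\bar q(s_0)\geq\frac12$, so $\bar q\geq q(\cdot-s_0)$. Hence
$\int_{s'}^sg'(\bar q)\leq C-3c_*(s-s')$ for $s_0\leq s'\leq s$. As long as $s\leq L$ and
$C_1|D|\leq c_*$ on $[s_0,s]$, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
|D(s)|\leq C\int_{-L}^Le^{-2c_*|s-s'|}|\beta(s')|\,ds'\leq C\kappa_0.
\end{equation}
If $\kappa_0$ is small enough, continuity shows that \eqref{eq:duhamel} holds on all of $[s_0,L]$.
If $s_0>-L$, then $\bar q(s_0)\leq\frac12$. The same argument, run backwards and using $g'(0)>0$,
proves \eqref{eq:duhamel} on $[-L,s_0]$.

We multiply \eqref{eq:duhamel} by $e^{-\gamma|s|/2}\leq e^{\gamma|s-s'|/2}e^{-\gamma|s'|/2}$ and apply
Young's convolution inequality. Outside $[-L,L]$ we use $|D|\leq1$. This yields
\[
\int_\R D^2e^{-\gamma|s|}\,ds\leq CI+Ce^{-\gamma L}.
\]
If $\|\beta\|_{L^2(\R)}\leq\kappa_0$, we let $L\to\infty$. Otherwise we choose $L$ with
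$\|\beta\|_{L^2(-L,L)}=\kappa_0$, and then $\kappa_0^2e^{-\gamma L}\leq I$. In both cases
\eqref{eq:1d} follows.

\textit{Step 2: Higher dimensions.}
After a rotation, $n$ is the first coordinate vector. Write $y=(s,y')$ and
$\mu(y):=\prod_{i=1}^de^{-\gamma|y_i|}=e^{-\gamma|s|}\mu'(y')$. Then $cG\leq\mu\leq e^{-\gamma|y|}$.
The function $u:=\min\{f,1\}$ satisfies, by \eqref{eq:g1},
\[
\int\big(|f-u|^2+|\nabla_{y'}u|^2+|\partial_su-g(u)|^2\big)\mu\,dy\leq CJ_n[f].
\]
The product of exponential measures $\mu'\,dy'$ satisfies a Poincar\'e inequality. We apply it for each
fixed $s$. It shows that the $\mu'$-average over $y''\in\R^{d-1}$ of
\[
\int|u(s,y')-u(s,y'')|^2\mu(s,y')\,ds\,dy'+\int_\R|\partial_su-g(u)|^2(s,y'')e^{-\gamma|s|}\,ds
\]
is at most $CJ_n[f]$. We pick $y''$ such that this expression is at most its average and
$u(\cdot,y'')\in H^1_{\mathrm{loc}}(\R)$. Applying \eqref{eq:1d} to $u(\cdot,y'')$ finishes the proof.
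\end{proof}

\begin{lemma}\label{lem:res}
Let $\kappa>0$ and $z:=Z(\log(G*f^2+\kappa^2))$. Then $|\nabla z|+|\nabla^2z|\leq C$, and the field
\[
\mathsf R_n[f,z]:=g(f)(\nabla z-n)+\tfrac12\big(g(f)-fg'(f)\big)(n\cdot\nabla z)\,n+\tfrac12f\,\nabla^2z\,n
\]
satisfies $\int_{B_1}|\mathsf R_n[f,z]|^2\,dy\leq C(J_n[f]+\kappa^2)$.
\end{lemma}

\begin{proof}
Let $r:=G*f^2+\kappa^2$. By \eqref{eq:G} we have $|\nabla^kr|\leq C_kr$, which gives the bound on
$\nabla z$ and $\nabla^2z$. For $h\in\R$ let
\[
\bar q:=q_{n,h},\qquad\bar r:=G*\bar q^2,\qquad\bar z:=Z(\log\bar r),\qquad
\Delta_h^2:=\int|f-\bar q|^2G\,dy+\kappa^2.
\]
The first two derivatives of $\bar z$ are bounded as well. By \eqref{eq:Z} and \eqref{eq:zeta}, we have
$\mathsf R_n[\bar q,\bar z]=0$.

For $y\in B_1$ it holds that $G(y-\cdot)\leq CG$. The Cauchy--Schwarz inequality and $\kappa^2\leq r$
thus give, on $B_1$,
\[
\sum_{k=0}^2|\nabla^k(r-\bar r)|\leq C\,G*\big(|f-\bar q|(f+\bar q)\big)+\kappa^2\leq C\tau(r+\bar r),
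\qquad\tau:=\frac{\Delta_h}{\sqrt{r+\bar r}}.
\]
At points where $\tau$ is below a small constant, $r$ and $\bar r$ are comparable, and
$|\nabla^k(\log r-\log\bar r)|\leq C\tau$ for $k=0,1,2$. The bounds on $Z',Z'',Z'''$ then imply
\[
|\nabla(z-\bar z)|+|\nabla^2(z-\bar z)|\leq C\tau.
\]
At all other points this holds because the left hand side is bounded. The monotonicity of $q$ gives
$\bar r\geq\frac12\bar q^2$, and so $\bar q\tau\leq C\Delta_h$. We now subtract
$\mathsf R_n[\bar q,\bar z]$ and use \eqref{eq:g1} and \eqref{eq:g2}. On $B_1$ we find
\[
|\mathsf R_n[f,z]|\leq C\big(|f-\bar q|+g_-(f)+\bar q\tau\big)\leq C\big(|f-\bar q|+g_-(f)+\Delta_h\big).
\]
We integrate the square, take the infimum over $h$, and apply Lemma~\ref{lem:rigid}.
\end{proof}

\subsection{Time evolution of the virial functional}
We return to the weak solution. With $G_\eps:=\eps^{-d}G(\cdot/\eps)$ and $a$ from \eqref{eq:stretch},
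define
\[
r:=G_\eps*\rho+\eps^2,\qquad z:=Z(\log r),\qquad X:=\eps z\,a\,\no,\qquad
\mathcal M:=\int\vp w\cdot X\,dx.
\]
The field $X$ is supported in $\TT$, where $|\no|=1$.

\begin{proposition}\label{prop:virial}
At all admissible times $t$ we have $|\mathcal M(t)|\leq C\eps$ and
\[
\Big|\mathcal M(t)-\mathcal M(0)-\int_0^t\mathcal S\,dt'\Big|\leq C\int_0^t(E+\eps)\,dt'.
\]
\end{proposition}

\begin{proof}
The proof has five steps. We write $Y:=\eps\nabla z$, $\omega(y):=(1+|y|^2)e^{-\gamma|y|}$ and
$\omega_\eps:=\eps^{-d}\omega(\cdot/\eps)$.

\textit{Step 1: Bounds on the multiplier.}
By Lemma~\ref{lem:Z} we have $|z|\leq C(\log r)_-$. Together with $r\geq\eps^2$ and \eqref{eq:G},
this gives
\begin{equation}\label{eq:m1}
\eps|z|+|Y|+\eps|\nabla Y|+|\nabla X|\leq C,\qquad z^2\leq C/r.
\end{equation}
On any ball $B$ of radius $\eps$ we have $r\geq c\fint_B\rho\,dx$, and hence $\fint_B\rho/r\,dx\leq C$.
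A covering by such balls shows that $\int_\TT\rho/r\,dx\leq C$ and $\omega_\eps*(\rho/r)\leq C$.
By Fubini's theorem the latter bound implies
\begin{equation}\label{eq:m2}
\int\frac\rho r\,(\omega_\eps*k)\,dx\leq C\int k\,dx\qquad\text{for all measurable }k\geq0.
\end{equation}
Since $|Y|\leq C\eps(G_\eps*|\nabla\rho|)/r$, we deduce from \eqref{eq:m1}, \eqref{eq:m2} and
\eqref{eq:c2} that
\begin{equation}\label{eq:m3}
\int_\TT\rho z^2\,dx\leq C,\qquad\int\rho|Y|\,dx\leq C(E+\eps).
\end{equation}
In particular $\|\vp X\|_{L^2}\leq C\eps$, and therefore $|\mathcal M|\leq C\eps$.

\textit{Step 2: The kinetic terms.}
We test \eqref{eq:mass} with translates of $G_\eps$ and of its derivatives. After a modification at
non-admissible times, $r$ and its spatial derivatives are therefore Lipschitz in $(x,t)$, and
$\partial_tr=-\Div(G_\eps*j)$. Thus $X$ may be used in \eqref{eq:mom}, and $v\cdot X$ may be used in
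\eqref{eq:mass}. Subtracting the two identities, we get
\begin{equation}\label{eq:M1}
\begin{aligned}
\mathcal M(t)-\mathcal M(0)&=\int_0^t\big(\mathcal P[X]+\mathcal K\big)\,dt',\\
\mathcal K&:=\int\vp w\cdot D_tX+w\otimes w:\nabla X-\vp X\cdot\big((w\cdot\nabla)v+\vp D_tv\big)\,dx.
\end{aligned}
\end{equation}
By Step~1, all terms of $\mathcal K$ except the first are $O(E+\eps)$. For the first one we note that
\[
D_tr(x)=-\int\nabla G_\eps(x-x')\cdot\Big(\vp(x')w(x')+\rho(x')\big(v(x')-v(x)\big)\Big)\,dx'.
\]
By \eqref{eq:G}, the Lipschitz continuity of $v$ and the Cauchy--Schwarz inequality,
\[
|\eps D_tr|^2\leq Cr\,\omega_\eps*\big(|w|^2+\eps^2\rho\big).
\]
As $|D_tX|\leq C\one_\TT(\eps|z|+|\eps D_tr|/r)$, the bounds \eqref{eq:m2} and \eqref{eq:m3} give
$\|\vp D_tX\|_{L^2}^2\leq C(E+\eps^2)$. Hence $\mathcal K=O(E+\eps)$. It remains to prove that
\begin{equation}\label{eq:goal}
\mathcal P[X]=\mathcal S+O(E+\eps).
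\end{equation}

\textit{Step 3: The stress in terms of $b$.}
We have
\[
P(\vp)=\tfrac12(\vp g'-g)g,\qquad\frac\eps4\nabla\rho=\frac{\sqrt\eps}2\vp b+\frac12\vp g\,\no.
\]
By \eqref{eq:g1}, the function $\vp g$ belongs to $W^{1,1}(\R^d)$, and on $\TT$
\[
\Div(\vp g\,\no)=\vp g\Div\no+(g+\vp g')\Big(\frac{\no\cdot b}{\sqrt\eps}+\frac g\eps\Big).
\]
We integrate the term $\frac12\vp g\,\no\cdot\nabla\Div X$ by parts and expand
$\eps\nabla\vp\otimes\nabla\vp$. The result is
\begin{align*}
\mathcal P[X]&=\int\Big(b\otimes b+\frac g{\sqrt\eps}(b\otimes\no+\no\otimes b)
-\frac{g^2}\eps(\mathrm{Id}-\no\otimes\no)\Big):\nabla X\,dx\\
&\quad+\frac{\sqrt\eps}2\int\vp b\cdot\nabla\Div X\,dx
-\frac12\int\Big(\vp g\Div\no+(g+\vp g')\frac{\no\cdot b}{\sqrt\eps}\Big)\Div X\,dx.
\end{align*}
Since $Y$ is a gradient, the definition of $X$ and \eqref{eq:m1} yield
\begin{align*}
\nabla X&=a\,\no\otimes Y+O(\eps|z|),&\Div X&=a\,\no\cdot Y+O(\eps|z|),\\
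\nabla\Div X&=a(\no\cdot\nabla)Y+O(1),&(\mathrm{Id}-\no\otimes\no):\nabla X&=\eps z\,a\Div\no.
\end{align*}
We collect the leading terms which are linear in $b$ by setting
\[
\mathbf R:=g(Y-\no)+\tfrac12(g-\vp g')(\no\cdot Y)\no+\tfrac\eps2\vp(\no\cdot\nabla)Y.
\]
With \eqref{eq:g1} we arrive at
\begin{equation}\label{eq:M2}
\begin{aligned}
\mathcal P[X]&=\mathcal S+\frac1{\sqrt\eps}\int a\,b\cdot\mathbf R\,dx-\int zg^2a\Div\no\,dx+\mathrm{Rem},\\
|\mathrm{Rem}|&\leq C\int_\TT|b|^2+\vp|g|+\sqrt\eps(1+|z|)\vp|b|+\eps|z|\frac{g_-}{\sqrt\eps}|b|\,dx.
\end{aligned}
\end{equation}
By Lemma~\ref{lem:coerc}, \eqref{eq:m1} and \eqref{eq:m3}, we have $\mathrm{Rem}=O(E+\eps)$.

\textit{Step 4: The curvature term.}
On $\TT$ it holds that
\[
g^2=g_-^2+\eps\,\no\cdot\nabla\psi-\sqrt\eps\,\one_{\{\vp<1\}}g\,\no\cdot b.
\]
We insert this identity and integrate the middle term by parts. Using $0\leq\psi\leq C\rho$, and
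$g\leq C\vp$ on $\{\vp<1\}$, we get
\[
\Big|\int zg^2a\Div\no\,dx\Big|\leq C\int_\TT\eps|z|\frac{g_-^2}\eps+\rho|Y|+\eps\rho|z|
+\sqrt\eps|z|\vp|b|\,dx\leq C(E+\eps).
\]
The last inequality follows again from \eqref{eq:c1}, \eqref{eq:m1} and \eqref{eq:m3}.

\textit{Step 5: The residual.}
Fix $x_0\in\TT$. We apply Lemma~\ref{lem:res} with $f(y)=\vp(x_0+\eps y)$, $n=\no(x_0)$ and
$\kappa=\eps$. The function $z$ of that lemma is then $z(x_0+\eps\,\cdot)$. With $x=x_0+\eps y$ we have
$|\no(x)-n|\leq C\eps|y|$, and hence
\[
|\nabla f-g(f)n|^2(y)\leq2\eps|b(x)|^2+C\eps^2|y|^2g(\vp(x))^2.
\]
For $|y|\leq1$, the vector $\mathbf R(x)$ differs from the field $\mathsf R_n$ at $y$ by at most
$C\eps(\vp+g_-)(x)$. Together with \eqref{eq:c1} this gives
\[
\fint_{B_\eps(x_0)}|\mathbf R|^2\,dx\leq C\,\omega_\eps*\big(\eps\ex+\eps^2g^2+\eps^2\rho\big)(x_0)+C\eps^2.
\]
We integrate over $x_0\in\TT$ and use that $|B_\eps(x)\cap\TT|\geq c\eps^d$ for $x\in\TT$. It follows that
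$\int_\TT|\mathbf R|^2\,dx\leq C\eps(E+\eps)$. Consequently,
\[
\frac1{\sqrt\eps}\Big|\int a\,b\cdot\mathbf R\,dx\Big|\leq C(E+\eps).
\]
By \eqref{eq:M2} and Step~4, this proves \eqref{eq:goal}.
\end{proof}

\section{Time evolution of the error in the phase indicators}\label{sec:weak}

\begin{lemma}\label{lem:weak}
At all admissible times $t$ we have $\Ew(t)\leq C\Ew(0)+C\int_0^tE\,dt'$.
\end{lemma}

\begin{proof}
Let $\|\phi_t\|_{W^{1,\infty}}\leq1$, and let $\phi$ solve $D_t\phi=0$ with $\phi(\cdot,t)=\phi_t$.
Then $\|\phi\|_{W^{1,\infty}(\R^d\times(0,T))}\leq C$. The flow of $v$ preserves volume and transports
the drop, so $\int\chi\phi\,dx$ is constant in time. Hence \eqref{eq:mass} gives
\[
\Big[\int(\rho-\chi)\phi\,dx\Big]_0^t=\int_0^t\!\!\int\vp w\cdot\nabla\phi\,dx\,dt'\leq C\int_0^t\sqrt E\,dt'.
\]
We take the supremum over $\phi_t$ and square.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

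\begin{proof}[Proof of Theorem~\ref{theo:main}]
For admissible $t$, abbreviate
\[
\mathcal A(t):=E(0)+\Ev(0)+\eps+\int_0^t(E+\Ev)\,dt'.
\]
Propositions~\ref{prop:F} and~\ref{prop:virial} give $F(t)\leq C\mathcal A(t)$. Lemma~\ref{lem:weak} and
\eqref{eq:L1} give $\Ew(t)\leq C\mathcal A(t)$. By \eqref{eq:EF}, Young's inequality, and
\eqref{eq:interp} with a sufficiently small $\lambda$,
\[
E+\Ev\leq F+\tfrac14E+C(\Ev+\eps)\leq F+\tfrac12E+C(\Ew+\eps).
\]
Therefore $E(t)+\Ev(t)\leq C\mathcal A(t)$, and Gronwall's lemma yields \eqref{eq:main1}. Finally,
$j-\chi v=\vp w+(\rho-\chi)v$. Hence \eqref{eq:main2} follows from \eqref{eq:main1} and \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nls}]
By Appendix~\ref{app}, Theorem~\ref{theo:main} applies at every time, provided that the initial mass and
energy are bounded. It therefore suffices to estimate $E(0)+\Ev(0)$. All quantities below are evaluated
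at $t=0$.

\textit{Step 1: Proof of i).}
The mass and the energy are bounded by assumption, and $\Ev\to0$. By \eqref{eq:c2} we have
$\psi_\eps\to\sigma\chi_0$ in $L^1$. Hence
\[
E=E_\eps[\vp_\eps,\Lambda_\eps]-\int j_\eps\cdot v\,dx+\frac12\int\rho_\eps|v|^2\,dx
+\int\psi_\eps\Div\xi\,dx\to0.
\]

\textit{Step 2: An ansatz, and proof of iii).}
Let $\mathsf D:=\sqrt\eps\nabla-iv$. For $u\in H^1$ and the associated quantities
\eqref{eq:madelung} we have $|\mathsf Du|^2=|w|^2+\eps|\nabla\vp|^2$ almost everywhere. Thus
\begin{equation}\label{eq:Eu}
E=\int\frac12|\mathsf Du|^2+\frac1\eps W(|u|)+\psi\Div\xi\,dx.
\end{equation}
Let $\vp_*:=q(s_\II/\eps)$. For this amplitude $b=0$ on $\TT$, so that
$\ex=(1-\eta)g(\vp_*)^2/\eps$. By the exponential decay of $g(q)$, both $\int\ex\,dx$ and
$\int|\vp_*^2-\chi_0|\vartheta\,dx$ are $O(\eps^2)$.

We take $u_{\eps,0}:=\vp_*\Theta$ with a locally Lipschitz function $\Theta\colon\R^d\to\mathbb C$ such that
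$|\Theta|\leq1$. Almost everywhere on $\{|\Theta|=1\}$ we have
$|\mathsf Du_{\eps,0}|^2=\eps|\nabla\vp_*|^2+\vp_*^2|\mathsf D\Theta|^2$. On $\{|\Theta|<1\}$ the integrand of
\eqref{eq:Eu} is bounded in modulus by $C\vp_*^2(|\mathsf D\Theta|^2+\eps^{-1})$, and so is its
counterpart for $\vp_*$. Comparing the two, we find
\begin{equation}\label{eq:data}
E+\Ev\leq C\eps^2+C\int\vp_*^2\Big(|\mathsf D\Theta|^2+\frac1\eps\one_{\{|\Theta|<1\}}\Big)dx.
\end{equation}
If the right hand side is bounded, then $u_{\eps,0}\in H^1$ has bounded mass and energy.

Suppose that $v_0=\nabla\Phi$ in $\Omega(0)$. We extend $\Phi$ to a function in $C_c^\infty(\R^d)$ and put
$\Theta:=e^{i\Phi/\sqrt\eps}$. Then $|\mathsf D\Theta|=|\nabla\Phi-v|\leq C(1-\chi_0)\vartheta$, so the right
hand side of \eqref{eq:data} is $O(\eps^2)$. This proves iii).

\textit{Step 3: Proof of ii).}
We superpose wave packets with random coefficients and project the sum to the unit circle. This is a
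variant of the averaging argument of Hardt, Kinderlehrer and Lin \cite{HKL}. Choose a real function
$\theta\in C_c^\infty(\R^d)$ with $\sum_{k\in\mathbb Z^d}\theta^2(\cdot-k)=1$, and let
\[
\phi_k(x):=\theta(\eps^{-1/4}x-k)\exp\big(i\,v(\eps^{1/4}k)\cdot x/\sqrt\eps\big).
\]
Then $\sum_k|\phi_k|^2=1$ and $\sum_k|\mathsf D\phi_k|^2\leq C\sqrt\eps$. Let $c_k$ be independent standard
complex Gaussian variables, and define
\[
\Xi:=\sum_kc_k\phi_k,\qquad\Theta:=\frac\Xi{\max\{|\Xi|,\eps\}}.
\]
The sum is locally finite, and $|\mathsf D\Theta|\leq|\mathsf D\Xi|/\max\{|\Xi|,\eps\}$ almost everywhere.

For fixed $x$, the variable $\Xi(x)$ is a standard complex Gaussian. Thus
\[
\mathbb P(|\Xi(x)|<\eps)\leq\eps^2,\qquad\mathbb E\max\{|\Xi(x)|,\eps\}^{-2}\leq C|\log\eps|.
\]
By Gaussian regression, $\mathsf D\Xi(x)=\mathsf c\,\Xi(x)+\Xi^\perp$, where $\mathsf c\in\mathbb C^d$ is
deterministic, $\Xi^\perp$ is independent of $\Xi(x)$, and
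$|\mathsf c|^2+\mathbb E|\Xi^\perp|^2\leq C\sqrt\eps$. The expectation of the right hand side of
\eqref{eq:data} is therefore at most $C\sqrt\eps|\log\eps|$. Some realization obeys the same bound, and
\eqref{eq:main2} gives ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Suppose that $\|E+\Ev\|_{L^\infty(0,T)}=o(\eps)$ along a sequence $\eps\to0$. By \eqref{eq:L1} and
$\Lambda=\vp v+w$, we have $j\to\chi v$ and $\Lambda\otimes\Lambda\to\chi v\otimes v$ in
$L^\infty(0,T;L^1)$. Let $X$ be a test field with compact support in the open space-time region occupied by
the liquid. On its support, $e\leq C\ex$ by \eqref{eq:c1}. Moreover, $|P(\vp)|\leq C(\vp|g|+g^2)$ by
\eqref{eq:g1}. It follows that
\[
|\mathcal P[X]|\leq C_X\big(E+\sqrt{E/\eps}\big)\to0.
\]
Passing to the limit in \eqref{eq:mom}, we find $\partial_tv+\Div(v\otimes v)=0$ in the liquid. Hence
$\nabla p=0$ there, contrary to the assumption.
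\end{proof}

\appendix
\section{Auxiliary facts on the two models}\label{app}

\subsection{Solutions of the Schr\"odinger equation are weak solutions}
We use the following known result. Let $d\in\{2,3\}$, and let $W$ be given by \eqref{eq:ex1} or
\eqref{eq:ex2}. For all initial data in $H^1(\R^d)$, equation \eqref{eq:nls} has a unique global solution
$u\in C(\R;H^1)$ which belongs to $L^{10}(\R^d\times(-T,T))$ for every $T$. This solution conserves mass
and energy. For the three-dimensional cubic--quintic equation, which is energy critical, this is proved in
\cite{Zh,TVZ}. The other three cases are subcritical and follow from the Strichartz theory in \cite{Caz},
because $W\geq0$. In all cases the linear term in the nonlinearity is removed by a time-dependent phase.

In particular, $\mathcal N:=\frac1{2\eps}W'(|u|)u/|u|$ belongs to $L^2(\R^d\times(0,T))$. Let $u_k$ and
$\mathcal N_k$ be spatial mollifications, and let $j_k:=\sqrt\eps\Im(\bar u_k\nabla u_k)$. The mollified
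equation gives
\begin{align*}
\partial_t|u_k|^2+\Div j_k&=\frac2{\sqrt\eps}\Im(\bar u_k\mathcal N_k),\\
\partial_tj_k+\eps\Div\Re(\nabla\bar u_k\otimes\nabla u_k)-\frac\eps4\nabla\Delta|u_k|^2
&=2\Re(\bar{\mathcal N}_k\nabla u_k)-\nabla\Re(\bar u_k\mathcal N_k).
\end{align*}
All products converge in $L^1(\R^d\times(0,T))$, and $|u_k|^2$ and $j_k$ converge in $C([0,T];L^1)$.
In the limit, the right hand sides become $0$ and
$\frac1\eps\nabla W(|u|)-\frac1{2\eps}\nabla(|u|W'(|u|))=-\frac1\eps\nabla P(|u|)$.

On $\{u\neq0\}$ we have $\sqrt\eps\,\bar u\nabla u/|u|=\sqrt\eps\nabla\vp+i\Lambda$, and $\nabla u=0$ almost
everywhere on $\{u=0\}$. Hence, as in \cite{AM},
\[
\eps\Re(\nabla\bar u\otimes\nabla u)=\eps\nabla\vp\otimes\nabla\vp+\Lambda\otimes\Lambda.
\]
This proves \eqref{eq:mass} and \eqref{eq:mom} for every $t$. Taking the trace shows that
$E_\eps[\vp,\Lambda]$ is the conserved energy of $u$, which gives \eqref{eq:energy}.

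\subsection{Solenoidal extension of the limit velocity}
The Piola transform $\hat v:=(\det\nabla\Psi)(\nabla\Psi)^{-1}\,v\circ\Psi$ is smooth on
$\overline{\Omega(0)}\times[0,T]$ and solenoidal. Extend it to a smooth field $\tilde v$ with compact support
in $B\times[0,T]$, where $B$ is a large ball. The set $O:=B\setminus\overline{\Omega(0)}$ is a connected
smooth domain. The function $\Div\tilde v(\cdot,t)$ vanishes to infinite order on $\partial O$ and has mean
zero in $O$.

The Bogovski\u{\i} operator $\mathcal B$ of $O$ is a linear right inverse of the divergence. For every $k$ it
maps the functions of mean zero in $H_0^k(O)$ boundedly into $H_0^{k+1}(O;\R^d)$; see
\cite[Section~III.3]{Gal}. We extend $\mathcal B(\Div\tilde v)$ by zero. Then
$\tilde v-\mathcal B(\Div\tilde v)$ is smooth in $(x,t)$, compactly supported and solenoidal, and it equals
$\hat v$ in $\Omega(0)$. Its inverse Piola transform is the extension used in Subsection~\ref{subsec:def}.

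\end{document}
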